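\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\eps}{\varepsilon}
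\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Met}{\mathrm{Met}_{\C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ran}{Ran}

\title{The $\Phi^4_3$ Model for Complex Variable Coefficients\\ and Kontsevich--Segal Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the $\Phi^4_3$ model on every closed three-manifold for complex variable coefficients. The only assumption is that the kinetic and quartic terms of the action have positive real part. The counterterms are local, being those of the model with frozen coefficients. We show that the renormalised partition function and correlation functions converge at every coupling, that their limits do not depend on the regularisation, and that these limits are holomorphic functions of the coefficient field. In particular, $\Phi^4_3$ extends holomorphically and covariantly to the whole Kontsevich--Segal domain of allowable complex metrics, as their axiom of positivity of energy requires on closed manifolds. It follows that stress-energy insertions of all orders exist, and that the Schwinger functions of an analytic metric are analytic at distinct points. The proof rests on a maximum principle for the Polchinski equation on complexified field space.
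\end{abstract}

\tableofcontents

\section{Introduction}

One of the central examples in the theory of singular SPDEs which grew out of \cite{Hai14,GIP15} is the dynamical $\Phi^4_3$ equation
\begin{equation}\label{eq:spde}
(\partial_t+L)u=-4\lambda u^3+\sqrt2\,\xi,\qquad L=-\partial_ia^{ij}\partial_j+m,
\end{equation}
where $\xi$ is a space-time white noise in three spatial dimensions. Its interest for quantum field theory lies in its formal invariant measure
\begin{equation}\label{eq:gibbs}
\exp\Big(-\int\Big[\tfrac12a^{ij}\partial_i\phi\,\partial_j\phi+\tfrac12m\phi^2+\lambda\phi^4\Big]dx\Big)\,\mathcal D\phi .
\end{equation}
For constant coefficients, the ultraviolet stability of \eqref{eq:gibbs} goes back to Glimm and Jaffe \cite{GJ73}. Later proofs include \cite{BCG80,BG20}.

Variable coefficients have been understood more recently. For a wide class of subcritical equations, Broux, Singh and Steele \cite{BSS25} proved that renormalised models converge, that the counterterms can be taken to be local functions of the coefficient field, and that the limiting model depends continuously on that field (see also \cite{Sin25,HS23}). On closed Riemannian three-manifolds, Bailleul, Dang, Ferdinand and T\^o \cite{BDFT23} constructed an invariant measure for \eqref{eq:spde}. It is unique \cite{Bai23} and covariant under isometries. All of these results concern real coefficients, and none of them says that the correlation functions of \eqref{eq:gibbs} can be differentiated with respect to $a$.

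Quantum field theory predicts a far more rigid dependence on the coefficients. The derivative with respect to the metric is the stress-energy tensor. Kontsevich and Segal \cite{KS21} have proposed to express the positivity of energy by asking that a theory extend holomorphically to a domain $\Met(M)$ of \emph{allowable} complex metrics. This domain contains the Riemannian metrics and has the Lorentzian ones on its boundary. It is singled out by free fields, and its use in physics, for instance in \cite{Wit21}, presupposes that interacting theories live on it as well. The rigorous work on complex metrics that we know of concerns linear fields \cite{Wro18}, theories that see only the volume form \cite{Wed24}, and $P(\phi)_2$ with certain constant coefficients \cite{JJM13}. For real metrics, gluing axioms are known for $P(\phi)_2$ \cite{Pic08,Lin24} and for $\Phi^4_3$ on flat cylinders \cite{BG25}. Analyticity of $\Phi^4_3$ in a small complex coupling constant is classical \cite{MS77}.

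Making $a$ complex changes the nature of the problem. The Gaussian part of \eqref{eq:gibbs} is then no longer a measure, a phenomenon that goes back to \cite{Cam60}. With an ultraviolet cut-off at frequency $N$, its total variation grows like $e^{cN^3}$. Taking absolute values therefore destroys every estimate, and neither correlation inequalities nor variational formulae apply. One can instead realise the covariance by a complex-valued Gaussian field, but then $\Re\int\lambda\phi^4$ need not be bounded below. For the same reason, the cubic term in \eqref{eq:spde} is no longer a damping term once $u$ is complex.

The goal of this paper is to construct \eqref{eq:gibbs} for all smooth complex coefficients such that $\Re a$, $\Re m$ and $\Re\lambda$ are positive, and to show that it depends holomorphically on them. This is Theorem~\ref{thm:main}. No smallness is required of the coupling or of the imaginary parts. As in \cite{BSS25}, the counterterms are local and come from freezing the coefficients. Corollary~\ref{cor:KS} specialises the result to complex metrics. To our knowledge, it is the first non-perturbative construction of an interacting, non-topological theory on the Kontsevich--Segal domain in a dimension greater than two.

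We treat closed manifolds only. The state spaces and gluing maps of a full Kontsevich--Segal functor are not constructed here, and our bounds degenerate as the metric approaches the Lorentzian boundary.

\subsection{Notations and Conventions}

Throughout, $M$ is a closed, connected, smooth manifold of dimension three. In the proofs we fix a background Riemannian metric, with distance $d$, volume $dx$ and Laplacian $\Delta$. We use $dx$ to identify densities with functions and operators with kernels, and we only use charts in which $dx$ is Lebesgue measure.

Pairings are bilinear. Thus $G(f,f')=\iint G(x,y)f(x)f'(y)\,dx\,dy$, the transpose of $G$ is $G^T$, and $G$ is symmetric if $G=G^T$. Real parts of kernels are taken pointwise, and $\Re G\ge0$ means that $\Re G(f,f)\ge0$ for all real $f$. The complexification of a real space $\cE$ is $\cE^\C$. A function on an open subset of a complex Fr\'echet space is holomorphic if it is continuous and holomorphic on complex lines.

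The parameter $t\ge1$ is a frequency scale, and \emph{a dot always denotes $t\partial_t$}. We use the Hermite polynomials
\[
H_2(y;c)=y^2-c,\qquad H_4(y;c)=y^4-6cy^2+3c^2 .
\]

\section{Setting and Main Results}\label{s:main}

\begin{definition}
A coefficient field is a tuple $\bc=(a,m,\lambda,r,f)$, where $m,\lambda,r,f$ are smooth complex densities on $M$ and $a$ is a smooth symmetric bilinear form on $T^*M$ with values in complex densities. We write $\bA$ for the set of coefficient fields such that, at every point, $\Re a$ is positive definite, $\Re m>0$ and $\Re\lambda>0$.
\end{definition}

The set $\bA$ is open and convex in the Fr\'echet space of all coefficient fields. The densities $r$ and $f$, which are a mass shift and a source, are unconstrained. For $\bc\in\bA$, the operator $L=-\partial_ia^{ij}\partial_j+m$ maps functions to densities and is invertible by the Lax--Milgram theorem. We write $C$ for its Green's kernel, which is symmetric.

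\begin{definition}
A regularisation is a pair $(h,\rho)$, where $h$ is a Riemannian metric on $M$ and $\rho\in C_c^\infty(\R;\R)$ equals $1$ near $0$. For integers $N\ge1$ we set $\rho_N=\rho(-\Delta_h/N^2)$ and $C^N=(\rho_N\otimes\rho_N)C$.
\end{definition}

Let $\cE$ be a finite dimensional space of real functions, and let $G\in\cE^\C\otimes\cE^\C$ be symmetric with $\Re G\ge0$. We write $\mu_G$ for the tempered distribution on $\cE$ with Fourier transform $p\mapsto e^{-G(p,p)/2}$. If $\Re G$ is positive definite on $\cE^*$, then $\mu_G$ is the complex measure
\[
\det(2\pi G)^{-1/2}e^{-G^{-1}(\phi,\phi)/2}\,d\phi .
\]
This is the case for $G=C^N$ and $\cE=\Ran\rho_N$, by \eqref{eq:factor} below.

We next define the counterterms. In a chart, the regularised Green's kernel with coefficients frozen at $x$ is
\begin{equation}\label{eq:frozen}
K^N_x(z)=\int_{\R^3}\frac{\rho\big(|\xi|^2_{h(x)}/N^2\big)^2}{a^{ij}(x)\xi_i\xi_j+m(x)}\,e^{iz\cdot\xi}\,\frac{d\xi}{(2\pi)^3},\qquad z\in\R^3 .
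\end{equation}
Writing $K=K_x^N$, we set
\begin{equation}\label{eq:cts}
\begin{gathered}
c_1(x)=K(0),\qquad c_2(x)=\int K^3\,dz,\qquad c_3(x)=\int K^4\,dz,\\
c_4(x)=\iint K(z)^2K(z')^2K(z-z')^2\,dz\,dz' .
\end{gathered}
\end{equation}
These depend on $x$ only through $a(x)$, $m(x)$ and $h(x)$. A linear change of variables shows that $c_1$ is a function on $M$, and that $\lambda^2c_2$, $\lambda^2c_3$ and $\lambda^3c_4$ are densities.

\begin{definition}
The renormalised potential and partition function are
\begin{align}
V^N(\phi)&=\int_M\Big[\lambda H_4(\phi;c_1)+(r+48\lambda^2c_2)H_2(\phi;c_1)-f\phi+12\lambda^2c_3-288\lambda^3c_4\Big],\label{eq:VN}\\
Z_N(\bc)&=\int_{\Ran\rho_N}e^{-V^N(\phi)}\,\mu_{C^N}(d\phi).\label{eq:ZN}
\end{align}
\end{definition}

The integral \eqref{eq:ZN} runs over a finite dimensional space of real fields. It converges absolutely and locally uniformly in $\bc$, so $Z_N$ is holomorphic on $\bA$.

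\subsection{Statement of Main Result}

\begin{theorem}\label{thm:main}
For every $\bc\in\bA$ the limit $Z(\bc)=\lim_{N\to\infty}Z_N(\bc)$ exists. The convergence is uniform on compact subsets of $\bA$, and $Z$ is holomorphic on $\bA$.

Furthermore, $Z$ does not depend on the regularisation, and $Z(\Psi^*\bc)=Z(\bc)$ for every diffeomorphism $\Psi\colon M'\to M$.

Finally, $Z(\bc)>0$ if $\bc$ is real. For real $\bc=(a,m,\lambda,r,0)$, the probability measures $\nu_N=Z_N(\bc)^{-1}e^{-V^N}\mu_{C^N}$ converge weakly on $\mathcal D'(M)$ to a non-Gaussian measure $\nu$, whose Laplace transform is $f\mapsto Z(a,m,\lambda,r,f)/Z(\bc)$.
\end{theorem}

By Cauchy's formula, all derivatives of $Z_N$ converge as well. This includes the unnormalised Schwinger functions $S_n(\bc)=D_f^nZ(\bc)\in\mathcal D'(M^n)$.

\begin{remark}
Since $\mu_{C^N}$ has total mass one, $Z$ is the partition function divided by that of the free field. For real coefficients, $\nu$ is the $\Phi^4_3$ measure in the usual sense of a limit of renormalised Gibbs measures. We do not prove here that it coincides with the invariant measure of \cite{BDFT23}.
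\end{remark}

A complex metric $g$ is allowable if the quadratic form $\omega\mapsto\omega\wedge*\omega$ on real $p$-forms has positive definite real part for every $p$ \cite[Definition 2.1]{KS21}. The cases $p=0$ and $p=1$ say that $\Re\vol_g>0$ and $\Re(g^{-1}\vol_g)>0$.

\begin{corollary}\label{cor:KS}
Let $\lambda_0>0$ and $r_0\in\R$. The function
\[
Z_M(g,f)=Z\big(g^{-1}\vol_g,\ \vol_g,\ \lambda_0\vol_g,\ r_0\vol_g,\ f\big)
\]
is holomorphic in $g\in\Met(M)$ and in the complex density $f$, and it is invariant under diffeomorphisms. In particular, the correlation functions $D_g^kD_f^nZ_M$ with $k$ stress-energy insertions exist as distributions for all $k$ and $n$. For every vector field $X$, the Ward identity
\begin{equation}\label{eq:ward}
D_gZ_M(g,f)[\mathrm{Lie}_Xg]+D_fZ_M(g,f)[\mathrm{Lie}_Xf]=0
\end{equation}
holds.
\end{corollary}

In flat space, analyticity of the Schwinger functions is usually deduced from translation invariance and reflection positivity. A general manifold offers neither, but holomorphy in the coefficients replaces both.

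\begin{corollary}\label{cor:analytic}
For every $\bc\in\bA$, the distribution $S_n(\bc)$ is smooth on the set of $n$-tuples of distinct points. If $M$ and $\bc$ are real analytic, then it is real analytic there.
\end{corollary}

\subsection{Strategy of Proof}

We write $C^N$ as the end point of a family $(C_t)_{t\le N}$ with $\Re\dot C_t\ge0$. The function $F_t=\mu_{C^N-C_t}*e^{-V^N}$ solves a backward heat equation with complex diffusivity, for which there is no maximum principle on real field space. However, $F_t$ is entire. On the space of complex fields $\phi=u+iv$, the function $-\log|F_t|$ solves a \emph{real} degenerate parabolic Hamilton--Jacobi equation, which does have a comparison principle. It is therefore enough to exhibit one subsolution. Ours has two parts.

\begin{enumerate}
\item The first is the real part of the effective potential, computed to third order in perturbation theory and evaluated on a field that is truncated pointwise at height slightly above $t^{1/2}$. The truncation creates errors where the field is large. But the truncation level grows with $t$, and differentiating it produces a positive term in the same region. Subcriticality is exactly the condition for this term to dominate.
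\item The second is a barrier $-\int(v/R_1)^n$, with $R_1$ again slightly above $t^{1/2}$. It absorbs all errors from the region where $v$ is large, which is where the quartic term has no sign. The one dangerous term that it creates is quadratic in its gradient. This term has the good sign because $\Re\dot C_t\ge0$.
\end{enumerate}

This bounds $Z_N$ locally uniformly on $\bA$. For real coefficients, the same computation and Girsanov's theorem give convergence. Vitali's theorem then gives convergence everywhere.

Several ingredients are borrowed. The flow equation is due to Polchinski \cite{Pol84}, and its non-perturbative use as a Hamilton--Jacobi equation goes back to Brydges and Kennedy \cite{BK87}. Finite order effective potentials were combined with a small field condition in \cite{BCG80}, and analyticity of Boltzmann weights in complex strips was exploited in \cite{GK85}. Approximate solutions of flow equations are used in \cite{Duc25,GM24}. Our use of Girsanov's theorem is in the spirit of \cite{BG20,BG21,GM24}. We believe the comparison principle for complex covariances and the subsolution to be new.

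\subsection{Article Structure}

Section~\ref{s:max} turns an approximate solution of the Polchinski equation into a non-perturbative bound. It uses no geometry and is written for the full subcritical range of quartic interactions. Section~\ref{s:green} constructs the scale decomposition of $C^N$ and compares it with the frozen kernels. Section~\ref{s:eff} constructs the approximate solution for $\Phi^4_3$. Section~\ref{s:proof} proves the results stated above. Appendix~\ref{app:pdo} lists the standard facts on pseudodifferential operators that we use.

\section{A Maximum Principle for the Complex Polchinski Equation}\label{s:max}

In this section we fix $\alpha,\beta>0$ with $2\alpha<\beta$. The field at scale $t$ will have size $t^\alpha$, and the covariance will be smoothing of order $\beta$, so that $2\alpha<\beta$ is the condition of subcriticality. For $\Phi^4_3$ we have $\alpha=\frac12$ and $\beta=2$. We also fix
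\[
0<\eps\le(\beta-2\alpha)/9\qquad\text{and an even integer $n$ with}\qquad(n-5)\eps\ge4(\alpha+3\eps).
\]

\subsection{Approximate Solutions and the Stability Bound}

We use three thresholds, whose dependence on $t$ is suppressed:
\[
R_1=t^{\alpha+\eps},\qquad R_2=t^{\alpha+2\eps},\qquad R=t^{\alpha+3\eps}.
\]
Our choice of $n$ gives $R^4\le t^{(n-5)\eps}$. Hence, for real $y$ with $|y|\ge R_2$,
\begin{equation}\label{eq:absorb}
R^4+y^4\le2R^4(y/R_1)^4\le2t^{-\eps}(y/R_1)^n .
\end{equation}
Let $\tau$ be the odd function with $\tau'(s)=\exp(-(|s|-1)_+^n)$. Then $\tau(s)=s$ on $[-1,1]$ and $|\tau|\le2$. We always write complex fields as $\phi=u+iv$, and we define the truncation of $\phi$ at scale $t$ by
\[
\phi^\flat=u^\flat+iv^\flat,\qquad u^\flat=R\,\tau(u/R),\qquad v^\flat=R_2\,\tau(v/R_2).
\]
In particular $\|\phi^\flat\|_\infty\le4R$.

A polynomial on $C(M;\C)$ is a finite sum $P(\phi)=\sum_j\int\phi^{\otimes j}\,dk_j$, where $k_j$ is a complex measure on $M^j$. Its derivatives $P'(\phi)$ and $P''(\phi)$ are measures on $M$ and $M^2$. For a measure or kernel $k$ on $M^j$, let $\|k\|$ be the least constant such that each of the $j$ marginals of $|k|$ is at most $\|k\|\,dx$. For $j=1$ this is the $L^\infty$ norm. We set
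\[
\|P\|_t=\sup_{\|\psi\|_\infty\le4R}\Big(|P(\psi)|+R\,\|P'(\psi)\|+R^2\|P''(\psi)\|\Big).
\]
For a continuous kernel $G$ we write $\Delta_GP=\iint G\,dP''$. Given a family of kernels $C_t$, the Polchinski operator is
\begin{equation}\label{eq:pol}
\cP(V)=\dot V_t+\tfrac12\Delta_{\dot C_t}V_t-\tfrac12\dot C_t(V_t',V_t').
\end{equation}

\begin{assumption}\label{ass}
We are given $1\le t_1<T$ and a constant $K_0$, and the following hold for $t\in[t_1,T]$.
\begin{enumerate}
\item $(\cE_t)$ is an increasing, right-continuous family of finite dimensional subspaces of $C(M;\R)$. The symmetric kernels $C_t\in\cE_t^\C\otimes\cE_t^\C$ are $C^1$ in $t$, with $\Re C_t\ge0$ and $\Re\dot C_t\ge0$. For each $t$ there are finitely many $e_k\in\cE_t^\C$ such that
\[
\dot C_t=\sum_ke_k\otimes e_k,\qquad|C_t(x,x)|+\sum_k|e_k(x)|^2\le K_0t^{2\alpha},\qquad\|\dot C_t\|\le K_0t^{-\beta}.
\]
\item The $V_t$ are polynomials of bounded degree, and $(t,\psi)\mapsto V_t(\psi)$ is $C^1$. There is a continuous function $\lambda$ with $K_0^{-1}\le\Re\lambda\le|\lambda|\le K_0$ such that
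\[
\Big\|V_t-\int\lambda\phi^4\Big\|_t\le K_0t^{-\eps}R^4 .
\]
Moreover $V_T(\phi)=\int(\lambda\phi^4+p_2\phi^2+p_1\phi+p_0)$ for continuous functions $p_j$.
\item For every $\phi\in\cE_t^\C$,
\[
|\cP(V)(\phi^\flat)|\le K_0t^{-\eps}\big(1+R^3\|\phi-\phi^\flat\|_{L^1}\big).
\]
\end{enumerate}
\end{assumption}

We make this assumption for the rest of the section. Unless stated otherwise, constants depend only on $K_0,\alpha,\beta,\eps,n$ and the volume of $M$. In particular, they do not depend on $T$ or on the dimension of $\cE_T$.

Let $F_t=\mu_{C_T-C_t}*e^{-V_T}$ on $\cE_T$. With $\kappa=\inf\Re\lambda$, we define
\begin{equation}\label{eq:WB}
W_t(\phi)=\Re V_t(\phi^\flat)+\kappa R^3\|u-u^\flat\|_{L^1},\qquad B_t(\phi)=\int(v/R_1)^n\,dx .
\end{equation}
Both functions are $C^1$ in $t$ and $C^2$ in $(u,v)$.

\begin{theorem}\label{thm:stab}
There are constants $t_*$ and $K_1$ such that, with $t_0=\max\{t_1,t_*\}$, the entire extension of $F_t$ satisfies
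\[
|F_t(\phi)|\le\exp\big(-W_t(\phi)+B_t(\phi)+K_1t^{-\eps}\big),\qquad t\in[t_0,T],\ \phi\in\cE_t^\C .
\]
In particular, $\log|F_t(u)|\lesssim R^4$ for all $u\in\cE_t$.
\end{theorem}

\subsection{The Comparison Principle}

We start with a qualitative bound, in which constants may depend on all of the data. We fix any Euclidean norm on $\cE_T$.

\begin{lemma}\label{lem:growth}
$F_t$ extends to an entire function on $\cE_T^\C$ which is $C^1$ in $t$ and solves $\dot F+\frac12\Delta_{\dot C_t}F=0$. For every $k>0$ there is $c_k$ such that
\[
|F_t(\phi)|\le c_k\,e^{-k|u|+c_k|v|^4}\qquad\text{for all }t\in[t_1,T].
\]
\end{lemma}

\begin{proof}
The function $F_T=e^{-V_T}$ is entire, and $|F_T(\phi)|\le c^{-1}\exp(-c|u|^4+c^{-1}|v|^4)$ for some $c>0$. A bound of the same form holds after multiplying by $e^{q\cdot\phi}$, for any fixed real $q$. Shifting the contour in the Fourier transform by a small imaginary multiple of $p|p|^{-2/3}$ therefore gives $|\hat F_T(p+iq)|\lesssim_qe^{-c'|p|^{4/3}}$ for real $p$. With $G=C_T-C_t$ and suitably normalised $dp$, we have
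\[
F_t(\phi)=\int\hat F_T(p)\,e^{ip\cdot\phi-G(p,p)/2}\,dp .
\]
Since $\Re G\ge0$, this proves the first claim. Now shift $p$ to $p+iq$. The modulus of the exponential is at most $\exp(-q\cdot u-p\cdot v+O_q(1+|p|))$. Hence $|F_t(\phi)|\lesssim_q\exp(-q\cdot u+O_q(|v|^4))$. Finitely many choices of $q$ give the second claim.
\end{proof}

For a real function $U_t(\phi)$, let $D_e$ denote the real directional derivative along $e\in\cE_t^\C$. We define
\begin{equation}\label{eq:H}
\cL U=\sum_kD_{e_k}^2U,\qquad\cH(U)=\dot U+\tfrac12\cL U-\tfrac12\Re\sum_k\big(D_{e_k}U-iD_{ie_k}U\big)^2 .
\end{equation}
If $U$ has gradients $\nabla_uU$ and $\nabla_vU$ with respect to $dx$, we write $\partial U=\nabla_uU-i\nabla_vU$. The last sum in \eqref{eq:H} is then $\dot C_t(\partial U,\partial U)$. If $V$ is holomorphic, the Cauchy--Riemann equations give $\cH(\Re V)=\Re\cP(V)$.

\begin{lemma}\label{lem:comp}
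Let $U$ be a continuous real function on $[t_0,T]\times\cE_T^\C$, of class $C^1$ in $t$ and $C^2$ in $(u,v)$, with $U_t(\phi)\le c^{-1}(1+|u|)-c|v|^n$ for some $c>0$. Suppose that $U_T\le\Re V_T$, and that $\cH(U)>0$ whenever $t<T$ and $\phi\in\cE_t^\C$. Then $|F_t|\le e^{-U_t}$ on $\cE_t^\C$ for all $t\in[t_0,T]$.
\end{lemma}

\begin{proof}
The family $\cE_t$ is increasing and has finitely many jumps. By downward induction, it suffices to consider an interval $[s,s']$ such that $\cE_t=\cE$ on $[s,s')$ and the claim holds at $s'$.

Since $n>4$, Lemma~\ref{lem:growth} shows that the continuous function $|F|e^U$ tends to zero at infinity in $[s,s']\times\cE^\C$. If its supremum exceeds $1$, then it is attained at a point $(t,\phi)$ with $t<s'$ and $F_t(\phi)\ne0$. Near this point we have $\cP(-\log F)=0$, so $w=-\log|F|$ satisfies $\cH(w)=0$. Since $U-w$ is maximal at $(t,\phi)$, the first derivatives of $U$ and $w$ along $\cE^\C$ agree there, while $\cL U\le\cL w$ and $\dot U\le\dot w$. Hence $\cH(U)\le\cH(w)=0$ at $(t,\phi)$, which is a contradiction.
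\end{proof}

\subsection{Construction of a Subsolution}

The following lemma contains the main computation of the paper.

\begin{lemma}\label{lem:HW}
If $t_*$ is large enough, then for $t\in[t_0,T]$ and $\phi\in\cE_t^\C$,
\[
-t^{-\eps}(1+B_t)\ \lesssim\ \cH(W)\ \lesssim\ t^{-\eps}(1+B_t)+\int_{\{|u|>R\}}u^4\,dx .
\]
\end{lemma}

\begin{proof}
We write $V'$ and $V''$ for the derivatives of $V_t$ at $\phi^\flat$. By Assumption~\ref{ass}(2), we have $\|V'\|\lesssim R^3$ and $\|V''\|\lesssim R^2$. We set
\begin{gather*}
\Omega=\{|v|>R_2\},\qquad\eta=\min\{(|u|/R-1)_+,1\},\qquad\zeta=\eta^{n-1}+\mathbf 1_\Omega,\\
\omega=\tau(u/R)-(u/R)\,\tau'(u/R).
\end{gather*}
For $s\ge1$, the number $\tau(s)-s\tau'(s)=\int_1^sy|\tau''(y)|\,dy$ lies between $1-\tau'(s)$ and $\min\{s(1-\tau'(s)),2\}$. The formula for $\tau'$ therefore gives
\begin{equation}\label{eq:tau}
1-\tau'(u/R)+|\tau''(u/R)|\lesssim\eta^{n-1},\qquad\sgn(u)\,\omega\asymp\eta^n .
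\end{equation}
We compare each of the three terms of $\cH(W)$ with the corresponding term of $\Re\cP(V)(\phi^\flat)$.

\emph{The scale derivative.} Let $\gamma=\alpha+3\eps$. We have $\dot u^\flat=\gamma R\omega$ and $|\dot v^\flat|\lesssim R_2\mathbf 1_\Omega$, and also $|u-u^\flat|=\sgn(u)(u-u^\flat)$. Hence
\[
\dot W=\Re\dot V_t(\phi^\flat)+\cG+O(R^4|\Omega|),
\]
where
\[
\cG=\gamma R\int|\omega|\big(\sgn(u)\Re V'-\kappa R^3\big)\,dx+3\gamma\kappa R^3\|u-u^\flat\|_{L^1}.
\]
Where $\omega\ne0$, we have $R\le|u^\flat|\le2R$ and $|v^\flat|\le2t^{-\eps}R$. Since $V'=4\lambda(\phi^\flat)^3+O(t^{-\eps}R^3)$, it follows that $\sgn(u)\Re V'\ge2\kappa R^3$ there, provided $t_*$ is large. By \eqref{eq:tau},
\begin{equation}\label{eq:gain}
\cG\asymp R^4\int\eta^n\,dx+R^3\|u-u^\flat\|_{L^1}.
\end{equation}

\emph{The second order term.} Let $e_k^\flat=D_{e_k}\phi^\flat=\tau'(u/R)\Re e_k+i\tau'(v/R_2)\Im e_k$. Then $|e_k^\flat|\le|e_k|$ and $|e_k^\flat-e_k|\lesssim\zeta|e_k|$. Moreover, both $D_{e_k}^2\phi^\flat$ and $D_{e_k}^2|u-u^\flat|$ are $O(R_2^{-1}\zeta|e_k|^2)$. The chain rule gives
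\[
\cL W=\sum_k\Big(\Re V''(e_k^\flat,e_k^\flat)+\Re\int V'\,D_{e_k}^2\phi^\flat+\kappa R^3\int D_{e_k}^2|u-u^\flat|\Big).
\]
Since $\sum_k|e_k(x)||e_k(y)|\le K_0t^{2\alpha}$, we obtain
\[
\big|\cL W-\Re\Delta_{\dot C_t}V_t(\phi^\flat)\big|\lesssim t^{2\alpha}\big(R^2+R^3R_2^{-1}\big)\int\zeta\lesssim t^{-\eps}R^4\int\zeta .
\]

\emph{The quadratic term.} We have
\[
\partial W=\tau'(u/R)\Re V'+i\tau'(v/R_2)\Im V'+\kappa R^3\sgn(u)\big(1-\tau'(u/R)\big),
\]
and therefore
\begin{equation}\label{eq:gradW}
|\partial W|\lesssim R^3,\qquad|\partial W-V'|\lesssim R^3\zeta .
\end{equation}
Since $t^{-\beta}R^2\le t^{-3\eps}$, this gives
\[
\big|\dot C_t(\partial W,\partial W)-\dot C_t(V',V')\big|\lesssim t^{-\beta}R^6\int\zeta\le t^{-\eps}R^4\int\zeta .
\]

\emph{Conclusion.} Adding the three estimates, we find that
\[
\cH(W)=\Re\cP(V)(\phi^\flat)+\cG+O\Big(t^{-\eps}R^4\int\eta^{n-1}+R^4|\Omega|\Big).
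\]
By \eqref{eq:absorb}, both $R^4|\Omega|$ and $R^3\|v-v^\flat\|_{L^1}$ are $O(t^{-\eps}B_t)$. By Assumption~\ref{ass}(3) and \eqref{eq:gain}, it follows that
\[
|\cP(V)(\phi^\flat)|\lesssim t^{-\eps}(1+B_t+\cG).
\]
For any $\delta>0$, Young's inequality gives $t^{-\eps}\eta^{n-1}\le\delta\eta^n+\delta^{1-n}t^{-n\eps}$, and $R^4t^{-n\eps}\le t^{-\eps}$. Taking $\delta$ small and $t_*$ large, we arrive at
\[
|\cH(W)-\cG|\le\tfrac12\cG+O\big(t^{-\eps}(1+B_t)\big).
\]
The lemma follows, since $0\le\cG\lesssim\int_{\{|u|>R\}}u^4$.
\end{proof}

\begin{lemma}\label{lem:terminal}
If $t_*$ is large enough and $T\ge t_*$, then $W_T-B_T\le\Re V_T$. For real fields, we have
\[
0\le\Re V_T(u)-W_T(u)\lesssim\int_{\{|u|>R\}}u^4\,dx .
\]
\end{lemma}

\begin{proof}
We take $t=T$, fix a point of $M$, and write $p(y)=\lambda y^4+p_2y^2+p_1y$. The bound on $V_T'$ in Assumption~\ref{ass}(2), applied to the constant fields $0$ and $R$, gives $|p_1|\lesssim t^{-\eps}R^3$ and $|p_2|\lesssim t^{-\eps}R^2$. The upper bound for real fields follows. It remains to prove the pointwise inequality
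\begin{equation}\label{eq:pointwise}
\Re p(\phi)-\Re p(\phi^\flat)-\kappa R^3|u-u^\flat|\ge-(v/R_1)^n .
\end{equation}

Suppose first that $|v|\le R_2$. Then $v^\flat=v$, and for real $|s|\ge R$ we have
\[
\sgn(s)\Re p'(s+iv)\ge\big(4\kappa-O(t^{-\eps})\big)|s|^3\ge\kappa R^3 .
\]
Integrating from $u^\flat$ to $u$ shows that the left hand side of \eqref{eq:pointwise} is non-negative.

Suppose next that $|v|>R_2$. Young's inequality gives $\Re p(\phi)-\kappa R^3|u|\gtrsim-(R^4+v^4)$, and $|p(\phi^\flat)|\lesssim R^4$. So \eqref{eq:pointwise} follows from \eqref{eq:absorb} if $t_*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By \eqref{eq:H},
\[
\cH(W-B)=\cH(W)-\dot B-\tfrac12\cL B+\Re\dot C_t(\partial W,\partial B)-\tfrac12\Re\dot C_t(\partial B,\partial B).
\]
The function $\partial B=-inR_1^{-1}(v/R_1)^{n-1}$ is purely imaginary. Since $\Re\dot C_t\ge0$, the last term is non-negative. Next, $-\dot B=n(\alpha+\eps)B$. Since $|y|^j\le1+y^n$ for $j\le n$, the bound \eqref{eq:gradW} gives
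\begin{align*}
|\cL B|&\lesssim t^{2\alpha}R_1^{-2}(1+B)=t^{-2\eps}(1+B),\\
|\dot C_t(\partial W,\partial B)|&\lesssim t^{-\beta}R^3R_1^{-1}(1+B)=t^{2\alpha-\beta+8\eps}(1+B)\le t^{-\eps}(1+B).
\end{align*}
Together with Lemma~\ref{lem:HW}, this shows that
\[
\cH(W-B)\ge n(\alpha+\eps)B-O\big(t^{-\eps}(1+B)\big)\gtrsim-t^{-\eps}
\]
if $t_*$ is large. Hence $U=W-B-K_1t^{-\eps}$ satisfies $\cH(U)=\cH(W-B)+\eps K_1t^{-\eps}>0$ for large $K_1$. By Lemma~\ref{lem:terminal}, we may apply Lemma~\ref{lem:comp} to $U$. The final claim holds because $W_t\gtrsim-R^4$ and $B_t$ vanishes on real fields.
\end{proof}

\subsection{Real Coefficients}

For real data, the truncated potential also approximates the partition function.

\begin{prop}\label{prop:real}
Suppose in addition that $C_t$ and $V_t$ are real and that $T\ge t_0$. Let $\mathcal Z=\int e^{-V_T}d\mu_{C_T}$. Then, with constants which may also depend on $t_0$,
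\[
\mathcal Z\gtrsim1,\qquad\Big|\mathcal Z-\int e^{-W_s}\,d\mu_{C_s}\Big|\lesssim s^{-\eps}\quad\text{for }s\in[t_0,T].
\]
Furthermore, there are random fields $X_T$ and $Y_T$ such that $X_T$ has law $\mu_{C_T}$ and
\[
e^{-V_T}\mu_{C_T}\lesssim\mathrm{Law}(Y_T),\qquad\|X_T-Y_T\|_\infty\lesssim\int_1^Tt^{-\beta}R^3\,\frac{dt}t .
\]
\end{prop}

\begin{proof}
Since $\dot C_t$ is real and positive semi-definite, we may take the $e_k$ to be real. Then $\cH(W)=\cP(W)$ on real fields.

Let $(X_t)_{t\in[t_0,T]}$ be a continuous centred Gaussian process with independent increments such that $X_t$ has covariance $C_t$. Let $Y$ solve
\[
Y_s=X_s-\int_{t_0}^s\dot C_t\nabla_uW_t(Y_t)\,\frac{dt}t .
\]
This is a finite dimensional equation with a bounded Lipschitz drift, and $Y_t\in\cE_t$. By \eqref{eq:gradW}, the integrand is $O(t^{-\beta}R^3)$ in $L^\infty$. This proves the bound on $X_T-Y_T$. Since $t^{-\beta}R^3\le t^\alpha$, it also gives $\E|Y_t(x)|^n\lesssim t^{n\alpha}$. By \eqref{eq:absorb},
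\begin{equation}\label{eq:rare}
\E\int_{\{|Y_t|>R\}}Y_t^4\,dx\lesssim t^{-\eps}.
\end{equation}

It\^o's formula shows that
\[
e^{-W_s(X_s)}=\mathcal M_s\exp\Big(-W_{t_0}(X_{t_0})-\int_{t_0}^s\cP(W)(X_t)\,\frac{dt}t\Big),
\]
where $\mathcal M$ is the stochastic exponential of $-\int\nabla_uW_t(X_t)\,dX_t$. Set
\[
I_s=W_{t_0}(Y_{t_0})+\int_{t_0}^s\cP(W)(Y_t)\,\frac{dt}t,\qquad I=I_T+(V_T-W_T)(Y_T).
\]
By Girsanov's theorem, for every measurable $\varphi\ge0$,
\[
\int e^{-W_s}\,d\mu_{C_s}=\E\,e^{-I_s},\qquad\int\varphi\,e^{-V_T}\,d\mu_{C_T}=\E\big[\varphi(Y_T)\,e^{-I}\big].
\]
By Lemmas~\ref{lem:HW} and~\ref{lem:terminal}, the variables $I_s$ and $I$ are bounded below by a constant. The same lemmas and \eqref{eq:rare} give $\E|I-I_s|\lesssim s^{-\eps}$ and $\E I\lesssim1$. The claims now follow from Jensen's inequality and the fact that $y\mapsto e^{-y}$ is bounded and Lipschitz on any half-line $[-c,\infty)$.
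\end{proof}

\section{Decompositions of Green's Kernels for Complex Coefficients}\label{s:green}

In this section and the next, we fix a regularisation and a compact set $\fK\subset\bA$. Implicit constants are uniform in $\bc\in\fK$, in all sufficiently large $N$ and, unless stated otherwise, in $t\in[1,N]$. We say that a quantity has a \emph{universal limit} if it converges as $N\to\infty$ to a limit that does not depend on the regularisation. The labels (P1)--(P4) refer to Appendix~\ref{app:pdo}.

\subsection{A Scale Decomposition with Increasing Real Part}

Let $\Lambda=(1-\Delta)^{1/2}$. The operator $L_0=\Lambda^{-1}L\Lambda^{-1}\in\Psi^0$ is symmetric, and $\Re L_0\gtrsim1$ on $L^2$. The real part of a symmetric operator is its Hermitian part. Hence $L_0$ is invertible, and
\[
\Re(L_0^{-1})=L_0^{-1}(\Re L_0)(L_0^{-1})^*\gtrsim1 .
\]
We write $L_0^{-1}=A+iA'$ with $A$ and $A'$ real, and set $J=\Lambda^{-1}A^{1/2}$ and $S=A^{-1/2}A'A^{-1/2}$. These operators are real, $S$ is symmetric, and
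\begin{equation}\label{eq:factor}
C=J(1+iS)J^T .
\end{equation}
By (P1) and (P2), the operators $J$, $J^{-1}$ and $S$ are bounded in $\Psi^{-1}$, $\Psi^1$ and $\Psi^0$ respectively.

Fix $\chi\in C_c^\infty((-1,1))$ which equals $1$ near $0$ and is non-increasing on $[0,1]$. Fix a smooth non-decreasing function $\vartheta$ on $[0,1]$ which vanishes on $[0,\frac12]$ and has $\vartheta(1)=1$. With $\chi_t=\chi(-\Delta/t^2)$ and $\vartheta_t=\vartheta(t/N)$, we define for $t\in[1,N]$
\begin{equation}\label{eq:Ct}
\Gamma_t=J\chi_t(1+iS)\chi_tJ^T,\qquad C_t=\rho_N\big[\Gamma_t+\vartheta_t(C-\Gamma_t)\big]\rho_N^T,\qquad G_t=C^N-C_t .
\end{equation}
Note that $G_N=0$. Let $\cF_t$ be the real span of the eigenfunctions of $-\Delta$ with eigenvalue at most $t^2$. We set
\[
\cE_t=\rho_NJ\cF_t\quad\text{for }t<N^{1/2},\qquad\cE_t=\Ran\rho_N\quad\text{for }t\ge N^{1/2}.
\]
This decomposition is not holomorphic in $\bc$. That is harmless, since we use it only for one $\bc$ at a time.

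\begin{prop}\label{prop:dec}
The pair $(\cE_t,C_t)$ satisfies Assumption~\ref{ass}(1) on $[1,N]$, with $\alpha=\frac12$, $\beta=2$ and a uniform constant $K_0$. Furthermore,
\begin{align}
|\dot C_t(x,y)|+t^{-1}|\nabla_x\dot C_t(x,y)|&\lesssim t\,\big(1+t\,d(x,y)\big)^{-8},\label{eq:Cdot}\\
\|\phi\|_{C^1}&\lesssim t^{12}\|\phi\|_{L^1}\qquad\text{for }\phi\in\cE_t^\C .\label{eq:bern}
\end{align}
For fixed $t<N^{1/2}$, the distribution $\mu_{C_t}$ is a complex measure on $\cE_t$ whose total variation is bounded uniformly in $N$ and $\bc\in\fK$.
\end{prop}

\begin{proof}
We have
\[
\dot C_t=\rho_N\big[(1-\vartheta_t)\dot\Gamma_t+\dot\vartheta_t(C-\Gamma_t)\big]\rho_N^T .
\]
Since $\Re\Gamma_t=J\chi_t^2J^T$ increases to $\Re C=JJ^T$, both $\Re C_t$ and $\Re\dot C_t$ are non-negative. The ranges of $C_t$ and $\dot C_t$ lie in $\cE_t^\C$.

We claim that $t^{2-k}\dot C_t$ is bounded in $\Psi^{-k}$ for every real $k$. For the first term this follows from (P3), because each of the two terms of $\dot\Gamma_t$ contains a factor $\dot\chi_t$. The second term is present only for $t\ge N/2$. It contains the factor $\rho_N$, and each term of
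\[
C-\Gamma_t=J\big[(1-\chi_t)(1+iS)+\chi_t(1+iS)(1-\chi_t)\big]J^T
\]
contains a factor $1-\chi_t$. So (P3) applies again. Now (P4) gives \eqref{eq:Cdot}, and hence $\|\dot C_t\|\lesssim t^{-2}$. As the kernel $C_1$ is bounded, it also gives $|C_t(x,x)|\lesssim t$.

Let $Q=1-\Delta/t^2$. By the claim, the symmetric finite rank operator $Q\dot C_tQ$ has norm $O(t^{-2})$ on $L^2$. Its Takagi factorisation reads $Q\dot C_tQ=\sum_ks_kw_k\otimes w_k$, where the $w_k$ are orthonormal for the Hermitian product and $0<s_k\lesssim t^{-2}$. The functions $e_k=s_k^{1/2}Q^{-1}w_k$ lie in the range of $\dot C_t$, and $\dot C_t=\sum_ke_k\otimes e_k$. Bessel's inequality and Agmon's inequality $\|w\|_\infty\lesssim\|w\|_{L^2}^{1/4}\|w\|_{H^2}^{3/4}$ give
\[
\sum_k|e_k(x)|^2\lesssim t^{-2}\|Q^{-1}\|^2_{L^2\to L^\infty}\lesssim t .
\]

To prove \eqref{eq:bern}, we first show that $\|\phi\|_{H^3}\lesssim t^6\|\phi\|_{L^2}$. If $t\ge N^{1/2}$, this holds because $\|\phi\|_{H^3}\lesssim N^3\|\phi\|_{L^2}$ on $\Ran\rho_N$. Otherwise $\phi=\rho_N\psi$ with $\psi\in J\cF_t^\C$. The mapping properties of $J^{\pm1}$ give $\|\psi\|_{H^k}\lesssim t^k\|\psi\|_{L^2}$ for $k=1,3$. By (P3),
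\[
\|\phi-\psi\|_{L^2}\lesssim N^{-1}\|\psi\|_{H^1}\lesssim N^{-1/2}\|\psi\|_{L^2}.
\]
For large $N$ we deduce that $\|\phi\|_{H^3}\lesssim\|\psi\|_{H^3}\lesssim t^3\|\phi\|_{L^2}$. In both cases, Sobolev embedding gives $\|\phi\|_{C^1}\lesssim t^6\|\phi\|_{L^1}^{1/2}\|\phi\|_{C^1}^{1/2}$, which is \eqref{eq:bern}.

Finally, let $t<N^{1/2}$, and let $y_j$ be the eigenvalues of the compression of $S$ to $\cF_t$. Then $\mu_{C_t}$ is the image under $\rho_NJ\chi_t$ of a product of one dimensional Gaussians with variances $1+iy_j$. Its total variation is at most $\prod_j(1+y_j^2)^{1/4}$, which is uniformly bounded for fixed $t$.
\end{proof}

We will estimate $G_t$ in terms of the kernel
\[
\Theta(x,y)=d(x,y)^{-1}\big(1+t\,d(x,y)\big)^{-4}.
\]
From here on, powers of $G_t$ and $\Theta$ are pointwise. Since $G_t=\int_t^N\dot C_s\,ds/s$, the bound \eqref{eq:Cdot} and interpolation give
\begin{equation}\label{eq:G}
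|G_t|\lesssim\Theta,\qquad|G_t(x,y)-G_t(x,z)|\lesssim d(y,z)^{1/4}\big(\Theta(x,y)^{5/4}+\Theta(x,z)^{5/4}\big).
\end{equation}
We also have
\begin{equation}\label{eq:Theta}
\|\Theta^q\|\lesssim t^{q-3}\quad(1\le q<3),\qquad\big\|\Theta(x,y)^j\,\Theta(x,z)^k\,\Theta(y,z)^l\big\|\lesssim t^{j+k+l-6}\quad\big((j,k,l)\in\mathcal I\big).
\end{equation}
Here $\mathcal I$ is the set of triples in $\{0,1,2\}^3$, other than $(2,2,2)$, with at most one zero entry. The first bound follows by integrating in polar coordinates. It implies the second when one exponent vanishes. In the remaining cases, $\Theta$ is smallest on the longest side of the triangle $xyz$. We move the exponent of that side to the other two sides, in such a way that both new exponents lie in $[1,\frac52]$, and apply the first bound twice.

\subsection{Freezing of Coefficients}

The next lemma is the reason why frozen counterterms suffice, and why the limit does not depend on the regularisation. We cover $M$ by finitely many compact subsets of charts. Below, $x$ lies in one of them and $|z|$ is small.

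\begin{lemma}\label{lem:freeze}
Fix $t$, and let $D^{\rm o}$ and $D^{\rm e}$ be the odd and even parts in $z$ of
\[
D(x,z)=G_t(x,x+z)-K_x^N(z).
\]
With constants that may depend on $t$, we have $|D^{\rm o}(x,z)|\lesssim1+|\log|z||$, and $D^{\rm e}$ is bounded in $C^{1/2}$ as a function of $(x,z)$. For all $w\in\R^3$,
\begin{equation}\label{eq:K}
|K_x^N(w)|+|\nabla_xK_x^N(w)|\lesssim|w|^{-1}(1+|w|)^{-4}.
\end{equation}
Moreover, $G_t(x,y)$ for $x\ne y$, $K_x^N(w)$ for $w\ne0$, and $D(x,0)$ have universal limits.
\end{lemma}

\begin{proof}
Say that a bounded family in $\Psi^k$ is \emph{even with leading part $p$} if its symbol in each chart is $p+p'+p''$, where $p,p',p''$ are bounded in $S^k,S^{k-1},S^{k-2}$ respectively, $p$ is even in $\xi$, and $p'$ is odd in $\xi$. In the composition formula (P1), the first correction contains exactly one $\xi$-derivative. So products of even families are even, and their leading parts multiply.

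The operator $L$ is even with leading part $a^{ij}\xi_i\xi_j+m$. By the parametrix construction, $C$ is even with leading part $(a^{ij}\xi_i\xi_j+m)^{-1}$. By (P3), $\rho_N$ is even with leading part $\rho(|\xi|_h^2/N^2)$. The same holds for $\rho_N^T$, which is the conjugate of $\rho_N$ by the smooth function $\vol_h/dx$.

Hence the symbol of $C^N$ is the symbol in \eqref{eq:frozen}, plus an odd symbol bounded in $S^{-3}$, plus a symbol bounded in $S^{-4}$. For fixed $t$, the kernel $C_t$ is bounded in $C^\infty$. The stated bounds now follow from (P4).

As $N\to\infty$, we have $G_t\to C-\Gamma_t$ as distributions. Likewise, $K_x^N$ converges to the kernel obtained by omitting $\rho$ from \eqref{eq:frozen}. Neither limit depends on the regularisation. By (P4), the kernels are equicontinuous away from their singularities, so the convergence is pointwise there. In particular, $D^{\rm e}(x,z)$ has a universal limit for $z\ne0$. Since $D^{\rm e}$ is equicontinuous, so does $D(x,0)=D^{\rm e}(x,0)$.
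\end{proof}

\section{Renormalised Effective Potentials}\label{s:eff}

We now verify the remaining parts of Assumption~\ref{ass}, with
\[
\alpha=\tfrac12,\qquad\beta=2,\qquad\eps=\tfrac1{200},\qquad T=N .
\]
We write $G=G_t$, and we denote evaluation at points by subscripts, as in $\lambda_x$ and $G_{xy}$.

\subsection{The Divergent Diagrams}

The counterterms will enter only through the four quantities
\begin{align*}
\sigma_t(x)&=c_1(x)-G_{xx},&E_t&=\iint\lambda_x\lambda_yG_{xy}^4-\int\lambda^2c_3+4\int\lambda^2c_2\,\sigma_t,\\
b_t(x)&=\lambda_x\int\lambda_yG_{xy}^3\,dy-\lambda_x^2c_2(x),&E'_t&=\iiint\lambda_x\lambda_y\lambda_zG_{xy}^2G_{xz}^2G_{yz}^2-\int\lambda^3c_4 .
\end{align*}

\begin{lemma}\label{lem:div}
For fixed $t$ and $x$, these four quantities have universal limits. They satisfy
\[
|\sigma_t|\lesssim t,\qquad|b_t|+|E_t'|\lesssim\log(2t),\qquad|E_t|\lesssim t\log(2t).
\]
\end{lemma}

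\begin{proof}
We first fix $t$, allow constants to depend on it, and prove boundedness and convergence. For $\sigma_t(x)=-D(x,0)$ this is part of Lemma~\ref{lem:freeze}.

For the other quantities we fix $x$ and a small $\delta>0$, and write $K=K^N_x$. We split the integrals over $M$, and those in \eqref{eq:cts}, according to whether or not all points lie within coordinate distance $\delta$ of the base point. By \eqref{eq:G} and \eqref{eq:K}, the outer parts have integrable majorants. For $E_t'$, this uses that two sides of the triangle then have length bounded below. By Lemma~\ref{lem:freeze} and dominated convergence, it remains to find integrable majorants for the inner parts.

For $b_t$, up to the factor $\lambda_x$, the inner integrand is
\[
\lambda_{x+z}(K+D)^3-\lambda_xK^3=O(|z|^{-5/2}).
\]

For $E_t$, up to the same factor, it is
\[
\lambda_{x+z}(K+D)^4-\lambda_xK^4-4\lambda_xK^3D^{\rm e}(x,0).
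\]
Since $|D^{\rm e}(x,z)-D^{\rm e}(x,0)|\lesssim|z|^{1/2}$, this equals
\[
(z\cdot\nabla\lambda_x)K^4+4\lambda_xK^3D^{\rm o}+O(|z|^{-5/2}).
\]
As $K$ is even, the first two terms integrate to zero over $|z|\le\delta$ for every $N$.

For $E_t'$, consider the triangle with vertices $x$, $x+z$, $x+z'$, and set $\varrho=|z|+|z'|$. On a side with difference vector $w$, Lemma~\ref{lem:freeze} gives $G=K(w)+O(\varrho^{1/2}|w|^{-1})$. So the inner integrand is
\[
O\big(\varrho^{1/2}|z|^{-2}|z'|^{-2}|z-z'|^{-2}\big),
\]
which is locally integrable on $\R^6$.

To obtain bounds that are uniform in $t$, we differentiate, using $\dot G=-\dot C_t$:
\begin{align*}
\dot\sigma_t(x)&=\dot C_t(x,x),\qquad\dot b_t(x)=-3\lambda_x\int\lambda_yG_{xy}^2\dot C_t(x,y)\,dy,\\
\dot E_t&=-4\iint\lambda_x\lambda_yG_{xy}^3\big(\dot C_t(x,y)-\dot C_t(x,x)\big)-4\int b_t(x)\dot C_t(x,x)\,dx,\\
\dot E'_t&=-6\iiint\lambda_x\lambda_y\lambda_z\,\dot C_t(x,y)\,G_{xy}G_{xz}^2G_{yz}^2 .
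\end{align*}
By \eqref{eq:Cdot}, \eqref{eq:G} and \eqref{eq:Theta}, these are $O(t)$, $O(1)$, $O(t+t\|b_t\|_\infty)$ and $O(1)$ respectively. We conclude by integrating from $t=1$.
\end{proof}

\subsection{The Effective Potential to Third Order}

We split $V^N=\cV_1+\cV_2+\cV_3$, where
\begin{gather*}
\cV_1=\int\big[\lambda H_4(\phi;c_1)-f\phi\big],\qquad\cV_3=-288\int\lambda^3c_4,\\
\cV_2=\int\big[(r+48\lambda^2c_2)H_2(\phi;c_1)+12\lambda^2c_3\big].
\end{gather*}
Let $V_t^{(j)}$ be the coefficient of $\theta^j$ in the formal power series
\[
-\log\Big(e^{\frac12\Delta_G}\,e^{-\theta\cV_1-\theta^2\cV_2-\theta^3\cV_3}\Big).
\]
This series is annihilated by $\cP$, and $G_N=0$. Hence $V_N^{(j)}=\cV_j$ and
\begin{equation}\label{eq:hier}
\dot V^{(j)}+\tfrac12\Delta_{\dot C_t}V^{(j)}=\tfrac12\sum_{k+l=j}\dot C_t\big(V^{(k)\prime},V^{(l)\prime}\big),\qquad j=1,2,3 .
\end{equation}

Wick's theorem expresses $V_t^{(j)}$ as a sum over connected graphs with propagator $G$. Loops at a single vertex replace $c_1$ by $\sigma_t$. Let $P^{(k)}_x$ be the $k$-th derivative of $y\mapsto\lambda_xH_4(y;\sigma_t(x))-f_xy$ at $y=\phi_x$. In particular, $P^{(3)}=24\lambda\phi$ and $P^{(4)}=24\lambda$. We obtain
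\begin{align}
V_t^{(1)}&=\int P^{(0)},\label{eq:V1}\\
V_t^{(2)}&=\int rH_2(\phi;\sigma_t)-\frac12\iint G_{xy}P^{(1)}_xP^{(1)}_y-\frac14\iint G_{xy}^2P^{(2)}_xP^{(2)}_y\notag\\
&\quad+24\iint\lambda_x\lambda_yG_{xy}^3(\phi_x-\phi_y)^2-48\int b_t\phi^2-12E_t,\label{eq:V2}\\
V_t^{(3)}&=\frac16\sum_{(j,k,l)\in\mathcal I}\iiint\frac{G_{xy}^jG_{xz}^kG_{yz}^l}{j!\,k!\,l!}\,P_x^{(j+k)}P_y^{(j+l)}P_z^{(k+l)}\notag\\
&\quad-\iint r_y\big(2G_{xy}P_x^{(1)}\phi_y+G_{xy}^2P_x^{(2)}\big)\notag\\
&\quad+96\iint P_x^{(1)}\,\Xi_{xz}\,\phi_z+48\iint P_x^{(2)}\,\Xi_{xz}\,G_{xz}+288E_t',\label{eq:V3}
\end{align}
where
\begin{equation}\label{eq:Xi}
\begin{aligned}
\Xi_{xz}&=\lambda_z\int G_{xy}\lambda_yG_{yz}^3\,dy-\lambda_z^2c_2(z)G_{xz}\\
&=\lambda_z\int\lambda_yG_{yz}^3(G_{xy}-G_{xz})\,dy+b_t(z)G_{xz}.
\end{aligned}
\end{equation}

Let us spell out how the counterterms were absorbed. At second order, the triple edge contributes $-48\iint\lambda_x\lambda_yG_{xy}^3\phi_x\phi_y$ and the quadruple edge contributes $-12\iint\lambda_x\lambda_yG_{xy}^4$. Adding $\int[48\lambda^2c_2(\phi^2-\sigma_t)+12\lambda^2c_3]$ gives the second line of \eqref{eq:V2}.

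At third order, the connected graphs on three quartic vertices that are not indexed by $\mathcal I$ have edge multiplicities $(1,0,3)$, $(1,1,3)$ or $(2,2,2)$, up to permutation. After inserting the values of $P^{(3)}$ and $P^{(4)}$, their coefficients are $96$, $48$ and $288$. The first two combine with the graphs that join a quartic vertex to the vertex $48\lambda^2c_2H_2$, whose coefficients are $-96$ and $-48$. This produces $\Xi$. The third combines with $\cV_3$.

Only one kernel in these formulae fails to be integrable uniformly in $N$, namely $G_{xy}^3$ in \eqref{eq:V2}. We remove its part at very short distances by setting
\begin{equation}\label{eq:Vt}
\begin{gathered}
\cS_t(\phi)=24\iint\chi\big(t^{15}d(x,y)\big)\,\lambda_x\lambda_yG_{xy}^3(\phi_x-\phi_y)^2,\\
V_t=V_t^{(1)}+V_t^{(2)}+V_t^{(3)}-\cS_t .
\end{gathered}
\end{equation}
Since $G_N=0$, we have $V_t=V^N$ at $t=N$.

\begin{prop}\label{prop:eff}
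Let $t_1\ge1+\|f\|_\infty^{2/3}$. Then $V_t$ satisfies Assumption~\ref{ass}(2) and (3) on $[t_1,N]$, with a uniform constant $K_0$ which does not depend on $f$. For fixed $t$ and $\psi\in C(M;\C)$, the number $V_t(\psi)$ has a universal limit.
\end{prop}

\begin{proof}
\emph{The kernel $\Xi$.} We use the second expression in \eqref{eq:Xi}. By \eqref{eq:G}, Lemma~\ref{lem:div} and the inequality $d\,\Theta\le1$,
\begin{equation}\label{eq:Xibd}
|\Xi_{xz}|\lesssim\int\Theta_{xy}^{5/4}\Theta_{yz}^{11/4}\,dy+t^{-1/4}\Theta_{xz}^{5/4}+\log(2t)\,\Theta_{xz}.
\end{equation}
By \eqref{eq:Theta} and Schur's test, this gives $\|\Xi\|\lesssim t^{-2}\log(2t)$ and $\|\Xi(x,\cdot)\|_{L^2}\lesssim t^{-1/2}\log(2t)$. Since $\|G(x,\cdot)\|_{L^2}\lesssim t^{-1/2}$, we also get
\[
\sup_x\int|\Xi_{xz}G_{xz}|\,dz\lesssim t^{-1}\log(2t).
\]

\emph{Size of $V_t$.} For $t\ge t_1$ we have $|f|\le t^{3/2}$ and $|\sigma_t|\lesssim t$. Hence $|P^{(k)}|\lesssim R^{4-k}$ whenever $\|\phi\|_\infty\le4R$, and
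\[
\Big\|V_t^{(1)}-\int\lambda\phi^4\Big\|_t\lesssim tR^2+t^{3/2}R\lesssim t^{-6\eps}R^4 .
\]
This is the only place where $f$ enters the estimates.

Write $\ell=R/t^{1/2}=t^{3\eps}$. We bound the norm $\|\cdot\|_t$ of each remaining term, using \eqref{eq:Theta} and Lemma~\ref{lem:div}.
\begin{itemize}
\item In \eqref{eq:V2}, the term with $q\in\{1,2\}$ edges is $O(t^{q-3}R^{8-2q})=O(t\ell^6)$.
\item The kernel $(1-\chi(t^{15}d))G^3$ has norm $O(\log(2t))$. So all other terms of $V_t^{(2)}-\cS_t$ are $O(R^2\log(2t))$.
\item In \eqref{eq:V3}, a term of the sum with $q=j+k+l\ge2$ edges is $O(t^{q-6}R^{12-2q})=O(\ell^8)$.
\item All other terms of \eqref{eq:V3} are $O\big((t^{-2}R^4+t^{-1}R^2+1)\log(2t)\big)=O(\ell^4\log(2t))$.
\end{itemize}
Let $\hat V^{(2)}=V^{(2)}-\cS$, and let $\hat V^{(j)}=V^{(j)}$ for $j=1,3$. Since $\ell^8=t^{0.12}$, we have shown that
\begin{equation}\label{eq:sizes}
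\|\hat V_t^{(j)}\|_t\lesssim t^{3-j+1/8},\qquad j=1,2,3 .
\end{equation}
Assumption~\ref{ass}(2) follows.

\emph{The error in the Polchinski equation.} By \eqref{eq:hier},
\begin{equation}\label{eq:res}
\cP(V)=-\frac12\sum_{\substack{k,l\le3\\k+l\ge4}}\dot C_t\big(\hat V^{(k)\prime},\hat V^{(l)\prime}\big)-\dot\cS-\frac12\Delta_{\dot C_t}\cS+\dot C_t\big(V^{(1)\prime},\cS'\big).
\end{equation}
We evaluate this at $\psi=\phi^\flat$, where $\phi\in\cE_t^\C$. By \eqref{eq:sizes}, the sum is $O(t^{-2}R^{-2}t^{2+1/4})=O(t^{-3/4})$.

Each of the other three terms is an integral over $\{d(x,y)\le t^{-15}\}$. On this set, both $\chi(t^{15}d)G^3$ and its scale derivative are $O(d^{-3})$. The remaining factors in the three integrands are, respectively,
\[
(\psi_x-\psi_y)^2,\qquad\dot C_t(x,x)-2\dot C_t(x,y)+\dot C_t(y,y),\qquad(\psi_x-\psi_y)(w_x-w_y),
\]
where $w=\dot C_tV^{(1)\prime}(\psi)$. Truncation is $1$-Lipschitz, so $|\psi_x-\psi_y|\lesssim\min\{R,\,d(x,y)\|\phi\|_{C^1}\}$. By \eqref{eq:Cdot}, we have $\|\nabla w\|_\infty\lesssim t^{-1}R^3$. The three factors are therefore bounded by a multiple of
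\[
d(x,y)\big(R\|\phi\|_{C^1}+t^2+t^{-1}R^4\big).
\]
The integral of $d^{-2}$ over $\{d\le t^{-15}\}$ is $O(t^{-15})$. By \eqref{eq:bern}, we have $\|\phi\|_{C^1}\lesssim t^{12}(R+\|\phi-\phi^\flat\|_{L^1})$. So the last three terms of \eqref{eq:res} are
\[
O\big(t^{-3}R^2+t^{-3}R\,\|\phi-\phi^\flat\|_{L^1}\big).
\]
This proves Assumption~\ref{ass}(3).

\emph{Convergence.} Fix $t$. By Lemmas~\ref{lem:freeze} and~\ref{lem:div}, the quantities $\sigma_t$, $b_t$, $E_t$, $E_t'$ and $G_{xy}$ for $x\ne y$ have universal limits. The majorants used above do not depend on $N$. Dominated convergence therefore applies, first to $\Xi_{xz}$ for $x\ne z$ by \eqref{eq:Xibd}, and then to every term of $V_t(\psi)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} -- Convergence of Renormalised Partition Functions}\label{s:proof}

It remains to combine the previous three sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
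\emph{Uniform bounds.} Let $\fK\subset\bA$ be compact. By Propositions~\ref{prop:dec} and~\ref{prop:eff}, Assumption~\ref{ass} holds with the same $K_0$ and $t_1$ for all $\bc\in\fK$ and all large $N$. Let $t_0$ be as in Theorem~\ref{thm:stab}. For $N>t_0^2$ we have
\begin{equation}\label{eq:Zsplit}
Z_N(\bc)=\int_{\cE_{t_0}}F_{t_0}\,d\mu_{C_{t_0}}.
\end{equation}
The integrand is uniformly bounded by Theorem~\ref{thm:stab}, and the total variation of $\mu_{C_{t_0}}$ is uniformly bounded by Proposition~\ref{prop:dec}. The finitely many remaining $Z_N$ are continuous, so
\[
\sup_N\sup_{\bc\in\fK}|Z_N(\bc)|<\infty .
\]
Since $\bA$ is metrisable and a convergent sequence together with its limit is compact, the family $(Z_N)$ is locally uniformly bounded. By Cauchy's estimates, it is equicontinuous.

\emph{Real coefficients.} Let $\bc$ be real and fix $s\ge t_0$. For large $N$, the measure $\mu_{C_s}$ is the law of $\rho_NX$, where $X$ is a Gaussian vector in $J\cF_s$ with covariance $\Gamma_s$. We have $\rho_NX\to X$ uniformly on $M$.

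The functions $W_s$ are bounded below and Lipschitz on $C(M;\R)$, uniformly in $N$, by Assumption~\ref{ass}(2). They have pointwise universal limits by Proposition~\ref{prop:eff}. Hence $\int e^{-W_s}d\mu_{C_s}$ has a universal limit $z_s$. Proposition~\ref{prop:real} gives
\[
\limsup_{N\to\infty}|Z_N(\bc)-z_s|\lesssim s^{-\eps}.
\]
So $Z_N(\bc)$ is a Cauchy sequence, and its limit $\lim_{s\to\infty}z_s$ does not depend on the regularisation. The limit is positive by the same proposition.

\emph{Complex coefficients.} Given $\bc\in\bA$, set $\bc_z=\Re\bc+z\Im\bc$. There is $\delta>0$ such that $\bc_z\in\bA$ on the whole strip $|\Re z|<\delta$. The holomorphic functions $z\mapsto Z_N(\bc_z)$ are locally uniformly bounded on this strip, and they converge for real $z$. By Vitali's theorem they converge on the strip, and in particular at $z=i$, where $\bc_z=\bc$.

The limit is determined by its values at real $z$, so it does not depend on the regularisation. By equicontinuity, the convergence is uniform on compact subsets of $\bA$, and $Z$ is holomorphic.

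\emph{Covariance.} The definition of $Z_N$ does not involve the background metric. It is unchanged if both $\bc$ and $h$ are pulled back by $\Psi$. Since $Z$ does not depend on $h$, we get $Z(\Psi^*\bc)=Z(\bc)$.

\emph{The limiting measure.} Let $\bc$ be real with vanishing source, and write $Z(f)=Z(a,m,\lambda,r,f)$. The characteristic functions of $\nu_N$ converge to the continuous function $f\mapsto Z(if)/Z(0)$. By L\'evy's continuity theorem for duals of nuclear Fr\'echet spaces \cite{Fer67}, the $\nu_N$ converge weakly to a probability measure $\nu$, which is symmetric. Exponential moments are bounded uniformly in $N$, so the Laplace transform of $\nu$ is $Z(f)/Z(0)$.

For real $f$, the measure $\mu_{C_{t_0}}$ in \eqref{eq:Zsplit} is a probability measure. Since $K_0$ does not depend on $f$, we may take $t_0\lesssim1+\|f\|_\infty^{2/3}$. Theorem~\ref{thm:stab} then gives
\[
\log Z(f)\lesssim t_0^{2+12\eps}\lesssim1+\|f\|_\infty^{3/2}.
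\]
This growth is subquadratic. If $\nu$ were Gaussian, all of its variances would vanish, and we would have $\nu=\delta_0$.

To exclude this, we use the last part of Proposition~\ref{prop:real}. Since $t^{-2}R^3=t^{-1/2+9\eps}$, it gives a constant $c$ with $\|X_N-Y_N\|_{L^2}\le c$ for all large $N$. Let $\Pi_k$ be the orthogonal projection onto $\cF_k$, and let $X_\infty$ be the Gaussian field with covariance $C$. Then
\[
\nu\big(\|\Pi_k\phi\|_{L^2}<1\big)\le\liminf_{N\to\infty}\nu_N\big(\|\Pi_k\phi\|_{L^2}<1\big)\lesssim\mathbb P\big(\|\Pi_kX_\infty\|_{L^2}\le1+c\big).
\]
The right hand side tends to zero as $k\to\infty$, because $C$ is not of trace class in dimension three. Hence $\nu\ne\delta_0$, and $\nu$ is not Gaussian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KS}]
The map sending $(g,f)$ to the stated coefficient field is holomorphic, takes values in $\bA$, and commutes with diffeomorphisms. The derivatives of a holomorphic function on a Fr\'echet space are continuous multilinear forms, so here they are distributions by the kernel theorem. Differentiating $Z_M(\Psi_s^*g,\Psi_s^*f)=Z_M(g,f)$ along the flow $\Psi_s$ of $X$ gives \eqref{eq:ward}.
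\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
Since $Z$ is continuous, it is bounded on a ball around $\bc$ for some $C^k$ norm. By Cauchy's estimates, $|S_n(\bc')(f_1,\dots,f_n)|\lesssim\prod_j\|f_j\|_{C^k}$ for $\bc'$ in a smaller ball. So for some fixed $s$, the map $\bc'\mapsto S_n(\bc')$ is bounded and holomorphic on that ball, with values in $H^{-s}(M^n)$.

Let $X_1,\dots,X_l$ be vector fields on $M$, and let $\hat X_j$ be the vector field on $M^n$ which acts as $X_j$ on each factor. For $z\in\R^l$ set $\Psi_z=e^{z_1X_1}\circ\dots\circ e^{z_lX_l}$. By covariance,
\begin{equation}\label{eq:covS}
(\Psi_z^{\times n})^*S_n(\bc)=S_n(\Psi_z^*\bc).
\end{equation}
Near $z=0$, the right hand side is a smooth $H^{-s}$-valued function of $z$. Hence every product of the operators $\hat X_j$ maps $S_n(\bc)$ into $H^{-s}$.

Let $y\in M^n$ have distinct entries. We can choose $X_1,\dots,X_{3n}$ such that the $\hat X_j(y)$ form a basis of $T_yM^n$. The operator $\sum_j\hat X_j^2$ is then elliptic near $y$, and all of its powers map $S_n(\bc)$ into $H^{-s}$. So $S_n(\bc)$ is smooth near $y$.

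In the analytic case we choose these $X_j$ to be analytic, which is possible because analytic vector fields are dense. Then $z\mapsto\Psi_z^*\bc$ extends holomorphically to a complex neighbourhood of $0$. So \eqref{eq:covS}, viewed as a distribution $\mathcal T$ on $\R^{3n}\times M^n$, is near $z=0$ the restriction of a solution of the Cauchy--Riemann equations in $z$.

We now use two properties of the analytic wave front set $\mathrm{WF}_A$ \cite[Theorems 8.6.1 and 8.5.1]{Hor90}. For a solution of a homogeneous equation with analytic coefficients, it lies in the characteristic set. Under a non-characteristic analytic pull-back, it is contained in the pull-back of the wave front set. It follows that every covector in $\mathrm{WF}_A(\mathcal T)$ has vanishing $z$-component.

On the other hand, $\mathcal T$ is the pull-back of $1\otimes S_n(\bc)$ by the analytic diffeomorphism $(z,y')\mapsto(z,\Psi_z^{\times n}y')$. A point $(y,\eta)\in\mathrm{WF}_A(S_n(\bc))$ would therefore give a covector in $\mathrm{WF}_A(\mathcal T)$ over $(0,y)$ with $z$-component $(\eta(\hat X_j))_j\ne0$. So there is no such point, and $S_n(\bc)$ is analytic near $y$.
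\end{proof}

\appendix

\section{Some Facts about Pseudodifferential Operators}\label{app:pdo}

We write $S^k$ for the symbols satisfying $|\partial_x^\mu\partial_\xi^\nu p|\lesssim(1+|\xi|)^{k-|\nu|}$ for all multi-indices $\mu,\nu$, and $\Psi^k$ for the corresponding Fr\'echet space of operators on $M$. A family is bounded in $\Psi^k$ if its symbols in charts are bounded in $S^k$ and its kernels are bounded in $C^\infty$ away from the diagonal.

\begin{enumerate}
\item[(P1)] Composition $\Psi^k\times\Psi^l\to\Psi^{k+l}$ is continuous. The symbol of a product is $pq-i\partial_\xi p\cdot\partial_xq$ modulo $S^{k+l-2}$, boundedly in the factors. Operators in $\Psi^k$ map $H^s$ to $H^{s-k}$, and $(1-\Delta)^{k/2}\in\Psi^k$. See \cite{Shu01}.

\item[(P2)] An element of $\Psi^0$ which is invertible on $L^2$ is invertible in $\Psi^0$, and inversion is continuous \cite{Bea77,Gra84}. By Cauchy's formula, the maps $A\mapsto A^{\pm1/2}$ are therefore continuous on the strictly positive elements of $\Psi^0$.

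\item[(P3)] Let $h$ be a Riemannian metric, and let $F\in C_c^\infty(\R)$ be constant near $0$. For $t\ge1$, the kernel of $F(-\Delta_h/t^2)$ is $O(t^{-\infty})$ in $C^\infty$ away from the diagonal. For each $k$, its symbol in a chart is
\[
F\big(|\xi|_h^2/t^2\big)+\sum_{1\le j<k}t^{-j}\psi_j(x,\xi/t)+t^{-k}\psi_{k,t}(x,\xi/t),
\]
where $\psi_{k,t}$ is bounded in $S^{-\infty}$. Each $\psi_j$ is a finite sum of terms $F^{(l)}(|\xi|_h^2)\,q(x,\xi)$ with $l\ge1$, where $q$ is a homogeneous polynomial in $\xi$ of degree $2l-j$. See \cite[Proposition 2.1]{BGT04} and its proof, or \cite[Chapter 14]{Zwo12}.

In particular, $\psi_1$ is odd and each $\psi_j$ vanishes near $\xi=0$. It follows that for every $k\ge0$,
\[
t^{-k}F(-\Delta_h/t^2)\ \text{ is bounded in }\Psi^{-k},\qquad t^k\big(F(0)-F(-\Delta_h/t^2)\big)\ \text{ is bounded in }\Psi^k .
\]

\item[(P4)] Let $\check p(x,z)$ be the inverse Fourier transform of $p(x,\xi)$ in $\xi$.
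\begin{itemize}
\item If $p$ is bounded in $S^{-2}$, then $|\check p|+|\nabla_x\check p|\lesssim|z|^{-1}(1+|z|)^{-4}$, and $\check p$ is bounded in $C^\infty$ away from $z=0$.
\item If $p$ is bounded in $S^{-3}$, then $|\check p|\lesssim1+|\log|z||$.
\item If $p$ is bounded in $S^{-4}$, then $\check p$ is bounded in $C^{1/2}$.
\item If $t^{-k}P_t$ is bounded in $\Psi^{-k}$ for every real $k$, then
\[
|P_t(x,y)|+t^{-1}|\nabla_xP_t(x,y)|\lesssim t^3\big(1+t\,d(x,y)\big)^{-8}.
\]
\end{itemize}
These bounds follow by summing over dyadic shells. By integration by parts, the part of a symbol in $S^k$ with $1+|\xi|\sim\nu$ has kernel $O(\nu^{3+k}(1+\nu|z|)^{-l})$ for every $l$, and each derivative costs at most a factor $\nu$.
\end{enumerate}

\end{document}
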